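\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\St}{\mathrm{St}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The generic failure of the Humphreys--Verma conjecture\\ via toric varieties}
\author{Claude}
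\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, in every positive characteristic, some projective indecomposable module for the Frobenius kernel of a special linear group does not lift to the group. We deduce that in each characteristic only finitely many simple groups satisfy the Humphreys--Verma conjecture, and that in large rank it fails for all but an exponentially small proportion of the restricted weights. The obstruction is computed by describing composition multiplicity spaces of tilting modules through the cohomology of a toric variety.
\end{abstract}

\section{Introduction}

Much of the representation theory of a reductive group in positive characteristic is controlled by its Frobenius kernel. Let $G$ be a semisimple, simply connected group over an algebraically closed field $\Bbbk$ of characteristic $p>0$, with maximal torus $T$ and Frobenius kernel $G_1$. Every simple $G_1$-module lifts to a $G$-module $L(\lambda)$ with $\lambda$ restricted \cite{Cur}. The Humphreys--Verma conjecture, which goes back to \cite{HV}, asserts that its projective cover $Q(\lambda)$ lifts as well. Donkin's tilting module conjecture \cite{Don} predicts further that the lift is a tilting module.

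Write $h$ for the Coxeter number. Lifts exist for $p\geq 3h-3$ \cite{Bal}, for $p\geq 2h-2$ \cite{Jan1}, and for $p\geq 2h-4$ \cite{BNPS3}. Bendel, Nakano, Pillen and Sobaje found counterexamples to Donkin's conjecture outside type A, in characteristics $2$ and $3$ \cite{BNPS1,BNPS2}. These rule out only one candidate for the lift, and in the first of them Donkin and Geranios have constructed another \cite{DG}. The recent survey \cite{BNPS4} records the Humphreys--Verma conjecture as open, and conjectures that in type A even Donkin's statement holds for all $p$.

Our starting point is the theorem of Baine and Hone \cite{BH} that composition multiplicities of tilting sheaves are ranks of cohomology groups of Richardson varieties. We find a description of the same kind for certain tilting modules restricted to $G_1T$, and keep track of the Chern classes and the Weyl group acting on the cohomology. Together these obstruct every possible lift. Throughout, we put
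\[
q=p \quad\text{if $p$ is odd},\qquad q=4\quad\text{if $p=2$},
\]
and we write $\widehat Q(\lambda)$ for the projective cover of $L(\lambda)$ as a $G_1T$-module.

\begin{thm}\label{thm:main}
Let $p$ be any prime and $G=SL_{4q}$. There is a restricted weight $\lambda_0$ such that $Q(\lambda_0)$ does not lift to $G$. More precisely:
\begin{enumerate}
\item the module $\widehat Q(\lambda_0)$ does not extend to $G_1N_G(T)$;
\item no nonzero $G$-module restricts on $G_1T$ to a direct sum of copies of $\widehat Q(\lambda_0)$.
\end{enumerate}
\end{thm}

In particular, the type A conjecture of \cite{BNPS4} is false. A diagram of type A can be placed almost anywhere in a Dynkin diagram of large rank, and the resulting obstructions accumulate. This also constrains the weaker problem of lifting some multiple of $Q(\lambda)$, studied in \cite{PS}.

\begin{thm}\label{thm:multiples}
Let $G$ be semisimple and simply connected. Suppose a restricted weight $\lambda$ agrees with $\lambda_0$ on $k$ pairwise orthogonal subdiagrams of type $A_{4q-1}$. If $d\geq1$ and $Q(\lambda)^{\oplus d}$ lifts to $G$, then $d\geq(4q)^k$.
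\end{thm}

It follows that in fixed characteristic almost no $Q(\lambda)$ lifts.

\begin{thm}\label{thm:generic}
Fix $p$, and let $G$ be simple and simply connected of rank $n$.
\begin{enumerate}
\item If $n\geq4q$, then the Humphreys--Verma conjecture fails for $G$.
\item There is $\kappa>0$, depending only on $p$, with the following property for large $n$. For all but a proportion $e^{-\kappa n}$ of the restricted weights $\lambda$, none of the modules $Q(\lambda)^{\oplus d}$ with $1\leq d\leq e^{\kappa n}$ lifts to $G$.
\end{enumerate}
\end{thm}

Combined with \cite{BNPS3}, this determines the range of validity of the conjecture up to a constant factor in every classical type. Our examples have $p<h$, and we do not decide the range $h\leq p<2h-4$.

In Section \ref{sec:obstruction} we show that a lift forces a class in $\Ext^2$, defined on a Levi subgroup, to vanish, and we deduce Theorems \ref{thm:multiples} and \ref{thm:generic} from Theorem \ref{thm:main}. Other cohomological approaches to lifting appear in \cite{PS,Sob}. Ours adapts the gluing of perverse sheaves \cite{Bei,MV}. The idea of realising a Chern class as a contravariant form in a larger group comes from Williamson \cite{Wil}. We prove Theorem \ref{thm:main} in Section \ref{ssec:main}, assuming that a certain $GL_{2q}$-module has a nonsplit subquotient. That subquotient is constructed in Sections \ref{ssec:toric}--\ref{ssec:subquotient}.

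\section{Obstructions to lifting projective modules}\label{sec:obstruction}

In this section we derive a necessary condition for the existence of a lift. We then show that the failure to lift passes from a Levi subgroup to the whole group.

\subsection{Recollections on Frobenius kernels}\label{ssec:frobenius}

We refer to \cite[II.3, II.9, II.11]{Jan2} for the following facts. Modules over $\Bbbk$ are finite dimensional. The simple $G_1T$-modules $\widehat L(\mu)$ and their projective covers $\widehat Q(\mu)$ are indexed by highest weights, and tensoring with a character $p\gamma$ replaces $\mu$ by $\mu+p\gamma$. A projective indecomposable $G_1$-module has isomorphic head and socle.

Suppose a $G$-module $Q$ restricts to $Q(\lambda)^{\oplus d}$. Its $G_1$-head is $L(\lambda)\otimes U^{(1)}$ for a $G$-module $U$ of dimension $d$, and
\begin{equation}\label{eq:head}
Q|_{G_1T}\cong\bigoplus_\gamma\widehat Q(\lambda+p\gamma)^{\oplus\dim U_\gamma}.
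\end{equation}
For semisimple $G$, a lift of $Q(\lambda)$ therefore restricts to $\widehat Q(\lambda)$.

\subsection{A class in $\Ext^2$}\label{ssec:gluing}

Let $H=GL_m$, with natural module $V$, and let $\fA\subset H$ be the alternating group. We write $T$ for the diagonal torus of whichever group is under discussion, and put
\[
\Gamma=H_1T\rtimes\fA,\qquad\Sigma=\fA\times\fA,\qquad\Omega=\sum_{i,j}E_{ij}\otimes E_{ji}.
\]
In this subsection $G=GL_{2m}$. We embed $H\times H$ as a Levi subgroup by $(g,g')\mapsto\mathrm{diag}(g,{}^tg'^{-1})$. The nilradicals $\fn^\pm$ are abelian, and $\fn^-\cong(\fn^+)^*\cong V^*\boxtimes V^*$. Let $\mathfrak p\supset\fn^+$ be the parabolic subalgebra. Induction of restricted enveloping algebras, $\Ind N=u(\mathfrak g)\otimes_{u(\mathfrak p)}N$, is an exact functor from $\Gamma\times\Gamma$-modules to $G_1T\rtimes\Sigma$-modules.

Fix an $H$-module $L$ which is simple over $H_1$, and set
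\[
Y_0=L\boxtimes L,\qquad Y_1=Y_0\otimes\fn^-=(L\otimes V^*)\boxtimes(L\otimes V^*).
\]
We grade modules by the centre of the first factor $H$, shifted so that $Y_0$ has degree $0$ and $Y_1$ has degree $-1$. The action of $\fn^+$ on $\Ind Y_0$ gives a map $\omega:Y_1\to\Hom(\fn^+,Y_0)=Y_1$. The formula $[E_{a',m+b'},E_{m+b,a}]=\delta_{bb'}E_{a'a}-\delta_{aa'}E_{m+b,m+b'}$ shows that
\begin{equation}\label{eq:omega}
\omega=-\Omega\boxtimes1-1\boxtimes\Omega.
\end{equation}

Let $\mathbf S$ be a simple $H_1T\times H_1T$-module of degree $-1$, with highest weight $\Lambda$. Suppose that a $G_1T\rtimes\Sigma$-module $Q$ restricts to $\widehat Q(\Lambda)^{\oplus d}$. For $N$ of degree $-1$ define
\[
\Phi N=\Hom_{G_1T}(Q,\Ind N).
\]
This is an exact functor to $\Sigma$-modules. It commutes with tensoring by $\Sigma$-modules, and $\dim\Phi N=d\,[N:\mathbf S]$.

\begin{prop}\label{prop:gluing}
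The following sequence has class zero in $\Ext^2_\Sigma$:
\[
0\to\Phi(\ker\omega)\to\Phi Y_1\xrightarrow{\ \omega\ }\Phi Y_1\to\Phi(\coker\omega)\to0.
\]
\end{prop}

\begin{proof}
Let $\fn^+$ act on $Y_0\oplus\Hom(\fn^+,Y_0)$ by evaluation, and let $\Xi$ be the module induced from this restricted $\mathfrak p$-module. Its part of degree $-1$ is $(Y_0\otimes\fn^-)\oplus\Hom(\fn^+,Y_0)=Y_1\oplus Y_1$, and $\fn^+$ kills the vectors $(a,-\omega a)$. The map $a\mapsto(a,-\omega a)$ thus gives a commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&\Ind(\ker\omega)&\to&\Ind Y_1&\xrightarrow{-\omega}&\Ind(\im\omega)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow\\
0&\to&\Ind Y_0&\to&\Xi&\longrightarrow&\Ind Y_1&\to&0,
\end{array}
\]
whose right vertical map is the inclusion.

The radical of $\Ind Y_0$ is its largest submodule in negative degrees, so its part of degree $-1$ is $\ker\omega$. Hence every composition factor of the kernel or cokernel of the left vertical map either lies in degrees $\leq-2$ or is the head of $\Ind Y_0$. None of these is $\widehat L(\Lambda)$, so this map becomes an isomorphism under $\Hom_{G_1T}(Q,-)$. The class of the top row in $\Ext^1_\Sigma(\Phi\im\omega,\Phi\ker\omega)$ therefore comes from $\Ext^1_\Sigma(\Phi Y_1,\Phi\ker\omega)$. Its image under the connecting homomorphism is zero, and this image is the class in the statement.
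\end{proof}

\subsection{Groups of larger rank}

\begin{proof}[Proof of Theorem \ref{thm:multiples}, assuming Theorem \ref{thm:main}]
Let $Q$ lift $Q(\lambda)^{\oplus d}$, let $U$ be as in \eqref{eq:head}, and let $\nu$ be a weight of $U$ of minimal height. We claim that $\nu$ is not orthogonal to any of the $k$ given subdiagrams $J$. Granting this, its orbit under the product of the Weyl groups $W_J$ has at least $(4q)^k$ elements, and the theorem follows.

Suppose $\nu$ is orthogonal to $J$. Let $M$ be the Levi subgroup attached to $J$, and $\mathfrak u^-$ the nilradical of the negative parabolic. Let $Q_J$ be the sum of the weight spaces of $Q/\mathfrak u^-Q$ with weights in $\lambda+p\nu+\mathbb ZJ$. This is an $M$-module. For an $M_1T$-module $N$ with weights in the same coset,
\[
\Hom_{M_1T}(Q_J,N)=\Hom_{G_1T}(Q,N'),
\]
where $N'$ is coinduced from the negative parabolic. This is exact in $N$, so $Q_J$ is projective over $M_1T$.

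Let $\gamma$ be a weight of $U$ such that $\widehat L(\lambda+p\gamma)$ occurs in $N'$. Then $p\gamma\in p\nu-\beta+\mathbb ZJ$, where $\beta$ is a sum of positive roots outside $\mathbb ZJ$. Average over $W_J$. The minimality of $\nu$ forces $\beta=0$, and forces all $W_J$-conjugates of $\gamma$ to have equal height. So $\gamma$ is $W_J$-invariant and equals its average $\nu$. By \eqref{eq:head}, $Q_J$ is a sum of $\dim U_\nu$ copies of the $M_1T$-projective cover indexed by $\lambda+p\nu$. Its restriction to the derived group $SL_{4q}$ of $M$ contradicts Theorem \ref{thm:main}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
As $n\geq4q\geq12$, the group is classical. Its diagram contains $\lfloor n/4q\rfloor$ pairwise orthogonal subdiagrams of type $A_{4q-1}$, so Theorem \ref{thm:multiples} gives (1). A uniformly random restricted weight agrees with $\lambda_0$ on each of them independently, with probability $p^{1-4q}$. By Hoeffding's inequality the number of agreements is at least half its expectation, except with probability exponentially small in $n$. Theorem \ref{thm:multiples} now gives (2).
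\end{proof}

\section{Composition series and their geometry}

In this section we prove Theorem \ref{thm:main}. We keep the notation $H,V,\fA,\Gamma,\Sigma,\Omega$ of Section \ref{ssec:gluing} and set $m=2q$. Thus $p$ divides $m$, and $\fA$ is perfect. Cohomology has coefficients in $\Bbbk$, and its degrees are halved.

\subsection{Recollections on translation functors}\label{ssec:translation}

Put $\rho=(0,-1,\dots,1-m)$, and let $Z[\sigma]$ be the baby Verma module of highest weight $(p-1)\rho+\sigma$. Then $Z[0]=\St$ is a Steinberg module. For $i\in\mathbb F_p$, let $\F_iN$ be the generalised $i$-eigenspace of $\Omega$ on $N\otimes V$, and let $\E_iN$ be that of $-\Omega$ on $N\otimes V^*$. These functors are exact and, as $p\mid m$, biadjoint. The nilpotent part of $\pm\Omega$ is called the \emph{dot}. The module $\F_iZ[\sigma]$ is filtered by the $Z[\sigma+\varepsilon_j]$ with $\sigma_j\equiv i$, and $\E_iZ[\sigma]$ by the $Z[\sigma-\varepsilon_j]$ with $\sigma_j\equiv i+1$. There are divided powers, with
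\begin{equation}\label{eq:divided}
\F_i^k\cong\F_i^{(k)}\otimes_{\Bbbk[x_1,\dots,x_k]^{S_k}}\Bbbk[x_1,\dots,x_k],
\end{equation}
where the $x_j$ are the dots. The same holds for $\E_i$. We abbreviate $\E=\E_0$ and $\F=\F_0$, and consider the tilting modules $M_k=\F^{(k)}\St$.

Let $C_k$ be the cohomology of $\Gr(k,m)$, and $C_k^+$ its augmentation ideal. Let $C_{k,l}$ be the cohomology of the variety of flags of dimensions $k\leq l$. We write $x_1,\dots,x_m$ for the Chern roots. The pair $(\F,\E)$ is an $\mathfrak{sl}_2$-categorification on $H$-modules \cite[\S7.5]{CR}, and $\St$ is a simple object killed by $\E$. The theory of minimal categorifications \cite[\S5]{CR} gives the following.
\begin{enumerate}
\item[(a)] $\End_H(M_k)=C_k$, with the dots acting as Chern roots.
\item[(b)] $\F^{(l-k)}M_k\cong M_l\otimes_{C_l}C_{k,l}$ and $\E^{(l-k)}M_l\cong M_k\otimes_{C_k}C_{k,l}$, compatibly with dots.
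\item[(c)] On modules of the same $\mathfrak{sl}_2$-weight as $M_2$, there is an isomorphism $\F\E\oplus\mathrm{id}^{\oplus(m-4)}\to\E\F$. Its components $\mathrm{id}\to\E\F$ are the unit followed by powers of the dot.
\end{enumerate}
Let $\pi_k=(x_1\cdots x_k)^{m-k}\in C_k$ be the class of a point, and put $L_k=\pi_kM_k$.

\begin{lem}\label{lem:simples}
The module $L_k$ is simple over $H_1$. For $k\leq l$ we have
\[
\E^{(l-k)}M_l=M_k\otimes1+C_l^+\,\E^{(l-k)}M_l,
\]
and $\pi_l(u\otimes1)=0$ if and only if $(x_1\cdots x_k)^{m-l}u=0$. Hence $\E^{(l-k)}L_l\cong M_k/\ker(x_1\cdots x_k)^{m-l}$.
\end{lem}

\begin{proof}
By adjunction and (b), $\End_{H_1}(M_k)$ has dimension $\binom mk$, so it equals $C_k$. Thus $M_k$ is a projective indecomposable $H_1$-module, and the socle element $\pi_k$ maps its head onto its socle. The other claims hold because $C_k$ surjects onto $C_{k,l}/C_l^+C_{k,l}=H^\bullet(\Gr(k,l))$, and because $(x_{k+1}\cdots x_l)^{m-l}$ belongs to a $C_k$-basis of $C_{k,l}$.
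\end{proof}

The module we study is $A=\E L_4$, with its dot $x$. Set
\[
A_j=\ker x^j,\qquad\bar A=A/(xA+A_1),
\]
and denote images in $\bar A$ by a bar. By Lemma \ref{lem:simples}, $A=M_3/\ker(x_1x_2x_3)^{m-4}$. The ring $C_3$ acts on it through $H^\bullet(\Gr(3,4))=\Bbbk[x]/(x^4)$, with $x_1x_2x_3$ acting as $-x^3$. Therefore $x^3A\cong L_3$, the image of $C_3^+M_3$ is $xA$, and the image of $\ker\pi_3$ is $A_3$.

\subsection{The main argument}\label{ssec:main}

Let $\Delta\subset\Bbbk^m$ be the $\fA$-module of vectors with coordinate sum zero. It contains $w=(1,\dots,1)$, and $D=\Delta/\Bbbk w$ is self-dual. An invariant functional on $\Delta$ takes one value on all the $e_i-e_j$, and additivity makes this value zero. So the class $u\in\Ext^1_\fA(D,\Bbbk)$ of $\Delta$ is nonzero. The next proposition, proved in Section \ref{ssec:subquotient}, finds this extension between the Jordan blocks of $x$ of sizes three and two.

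\begin{prop}\label{prop:key}
There are a $\Gamma$-module $S$ which is simple over $H_1T$, a $\Gamma$-submodule $R\subset A_3$, and a surjection $\varphi:R\to S\otimes\Delta$ factoring through $\bar R$, with the following properties. Put $R_2=R\cap A_2$.
\begin{enumerate}
\item We have $\varphi(R_2)=S\otimes\Bbbk w$, and $S$ is not an $H_1T$-composition factor of the kernel of $R/R_2\to S\otimes D$.
\item Every $\Gamma$-composition factor of $\bar A_2$ whose restriction to $H_1T$ contains $S$ is isomorphic to $S$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Over $H_1T$, write $S=L(\mu)\otimes p\mu'$ with $\mu$ restricted. As $S$ is $\fA$-stable, $\mu'$ is a power of the determinant. So the highest weight $\Lambda$ of $\mathbf S=S\boxtimes S$ is restricted for $H\times H$. Write $\Lambda=\lambda_0+p\gamma$, where $\lambda_0$ is restricted for $GL_{2m}$ and $\gamma$ is a character of $H\times H$. This defines $\lambda_0$.

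Suppose that a module contradicts (1) or (2). Let the scalar matrices act on it by $\lambda_0$, and tensor with $p\gamma$. We obtain a module $Q$ as in Section \ref{ssec:gluing}, and hence a functor $\Phi$. The $\Sigma$-module $\Phi\mathbf S$ is nonzero, and we claim that it is trivial. Since $\Sigma$ has no nontrivial characters, the head of $\Ind\mathbf S$ is $L(\lambda_0)\otimes p\gamma$ with its natural $\Sigma$-action. In case (1), $\Phi\mathbf S$ has dimension one. In case (2), it is dual to the module $U$ of \eqref{eq:head}, whose only weight is zero. This proves the claim.

Apply Proposition \ref{prop:gluing} with $L=L_4$. By \eqref{eq:omega}, the pair $(Y_1,\omega)$ has the direct summand $(A\boxtimes A,\,x+x')$, where $x$ and $x'$ are the dots of the two factors. So the sequence
\begin{equation}\label{eq:cone}
0\to K\to A\boxtimes A\xrightarrow{\ x+x'\ }A\boxtimes A\to K'\to0,
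\end{equation}
with $K$ the kernel and $K'$ the cokernel, has class zero after applying $\Phi$. Now consider the exact sequence
\begin{equation}\label{eq:square}
0\to R_2\boxtimes R_2\to(R\boxtimes R_2)\oplus(R_2\boxtimes R)\to R\boxtimes R\to(R/R_2)\boxtimes(R/R_2)\to0,
\end{equation}
and let $\alpha$ be its class after applying $\Phi$.

The maps $(x'-x,0)$ and $-x^2$ on the two middle terms define a morphism from \eqref{eq:square} to \eqref{eq:cone}. Hence the pushforward of $\alpha$ along $x'-x:R_2\boxtimes R_2\to K$ is zero. By Lemma \ref{lem:jordan} below, so is its pushforward to $\Phi(\bar A_2\boxtimes\bar A_2)$. The latter module has only trivial composition factors, by Proposition \ref{prop:key}(2). Since $\Sigma$ is perfect it is a trivial module, so its submodule $\Phi(\bar R_2\boxtimes\bar R_2)$ is a direct summand. The pushforward of $\alpha$ to this submodule therefore vanishes. So does its further pushforward along $\varphi\boxtimes\varphi$ to $\Phi\mathbf S$.

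On the other hand, $\varphi\boxtimes\varphi$ maps \eqref{eq:square} to the analogous sequence for $\Bbbk w\subset\Delta$, tensored with $\mathbf S$. By Proposition \ref{prop:key}(1), the map on the right-hand terms becomes an isomorphism under $\Phi$. The pushforward of $\alpha$ to $\Phi\mathbf S$ is therefore
\[
\pm(u\times u)\otimes\mathrm{id}\ \in\ \Ext^2_\Sigma(D\boxtimes D,\Bbbk)\otimes\End(\Phi\mathbf S).
\]
This is nonzero by the K\"unneth formula, a contradiction.
\end{proof}

The proof used the following piece of linear algebra.

\begin{lem}\label{lem:jordan}
There is a $\Gamma\times\Gamma$-map $\theta:K\to\bar A_2\boxtimes\bar A_2$ such that $\theta\big((x'-x)(a\otimes b)\big)=\bar a\otimes\bar b$ for all $a,b\in A_2$.
\end{lem}

\begin{proof}
Multiplication by $x$ identifies $\bar A_2$ with $(A_1\cap xA)/(A_1\cap x^2A)$. Decompose $A$ into Jordan blocks as a vector space. On a product of blocks of sizes $k$ and $l$, the kernel $K$ is spanned by the elements $\sum_{i+j=s}(-x)^i\otimes x^j$ with $s+1\geq k,l$. Such an element has nonzero image in $\bar A\boxtimes A$ only if $2\leq k\leq l=s+1$, and the image is then $\bar1\otimes x^{l-1}$. So $K$ maps to $\bar A\boxtimes(A_1\cap xA)$, and from there to $\bar A\boxtimes\bar A_2$. Only $k=l=2$ survives in this composite, which is the required map.
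\end{proof}

\subsection{A toric variety}\label{ssec:toric}

Consider the tilting module
\[
P=\F_{p-1}^{(q-1)}\cdots\F_2^{(q-1)}\F_1^{(q-1)}M_q.
\]
It is projective over $H_1T$. Its baby Verma factors are the $Z[p\varepsilon_I+\varepsilon_i]$ with $|I|=q-1$ and $i\notin I$, each occurring once; here $\varepsilon_I=\sum_{j\in I}\varepsilon_j$. The same pairs $(I,i)$ index the vertices $2\varepsilon_I+\varepsilon_i$ of the polytope
\[
\Pi=\{a\in[0,2]^m: a_1+\dots+a_m=2q-1\}.
\]
The edges at $(I,i)$ lead to its images under the transpositions $(i\,j)$ with $j\neq i$. Their directions $\pm(\varepsilon_i-\varepsilon_j)$ form a basis of the root lattice, so the toric variety $X_\Pi$ is smooth.

\begin{prop}\label{prop:toric}
The algebra $\cH=\End_{H_1T}(P)$ is isomorphic to $H^\bullet(X_\Pi)$. It is generated in degree one by $\eta,h_1,\dots,h_m$, subject to
\[
h_j(h_j-\eta)=0,\qquad\prod_{j\in J}h_j=0\ \ (|J|=q+1),\qquad\prod_{j\in J}(h_j-\eta)=0\ \ (|J|=q).
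\]
The group $\fA$ fixes $\eta$ and permutes the $h_j$. The map $C_q\to\cH$ is given by
\begin{equation}\label{eq:chern}
\prod_{j=1}^q(1-x_jv)=(1-\eta v)^{-q}\prod_{j=1}^m(1-h_jv).
\end{equation}
\end{prop}

\begin{proof}
We follow the deformation method of \cite{AJS} and its moment graph interpretation \cite{Fie}. Let $\bO=\Bbbk[[t_1,\dots,t_m]]$. We deform $H_1T$-modules over $\bO$ by letting $E_{jj}$ act in weight $\nu$ by $\nu_j+t_j$. Deformed projectives have baby Verma filtrations, and homomorphism spaces between them are free and commute with base change \cite[\S\S2--4]{AJS}. The functors $\E_i,\F_i$ and the isomorphism \eqref{eq:divided} deform, and the dot acts by $t_j$ on the factor indexed by $\sigma+\varepsilon_j$. The deformation of $\St$ is projective because $\St$ is. Thus $M_1$ and $P$ deform to projectives $M_{1,\bO}$ and $P_\bO$.

Since $\End_{H_1}(M_1)=\Bbbk[x_1]/(x_1^m)$, we have
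\begin{equation}\label{eq:rankone}
\End(M_{1,\bO})=\bO[x_1]\Big/\prod_j(x_1-t_j),\qquad\Hom(M_{1,\bO}\otimes p\gamma,M_{1,\bO})=0\ \ (\gamma\neq0).
\end{equation}
Over the fraction field, the modules $Z[p\varepsilon_I+\varepsilon_i]=Z[\varepsilon_i]\otimes p\varepsilon_I$ are therefore projective and mutually orthogonal, with scalar endomorphisms. So $\End(P_\bO)$ is a ring of $\bO$-valued functions on the vertices of $\Pi$. The dots provide the function $\eta(I,i)=t_i$ and all symmetric polynomials in the $t_j$ with $j\in I\cup\{i\}$.

Being free, $\End(P_\bO)$ is the intersection of its localisations at primes of height one. If such a prime contains no $t_a-t_b$, the dots separate all vertices modulo it, and no condition arises. At the prime $(t_a-t_b)$, the dots split $P_\bO$ into summands indexed by the orbits of the transposition $(a\,b)$. Consider an orbit with two elements, one of which is $(I,i)$.

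If $i\notin\{a,b\}$, both Verma factors are projective by \eqref{eq:rankone}. The summand splits, and again no condition arises. If $i\in\{a,b\}$, then $\eta$ generates the ring of pairs congruent modulo $t_a-t_b$, which has colength one in the ring of all pairs. A larger endomorphism ring would split the summand. Then $Z[\varepsilon_a]$ and $Z[\varepsilon_b]$ would both be projective over the localisation, contrary to \eqref{eq:rankone}.

So $\End(P_\bO)$ consists of the functions whose values at the ends of each edge are congruent modulo its direction. This is the completed ring of piecewise polynomial functions on the normal fan of $\Pi$. It is the completed $T$-equivariant cohomology of $X_\Pi$, and has the Stanley--Reisner presentation \cite[\S12.4]{CLS}. These descriptions hold over any field, since the fan is smooth. Put
\[
h_j(I,i)=t_j\quad(j\in I),\qquad h_j(I,i)=t_i\quad(j\notin I).
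\]
Up to sign, the facets $a_j=0$ and $a_j=2$ have classes $h_j-t_j$ and $h_j-\eta$. Setting $t=0$ gives the stated presentation. Equation \eqref{eq:chern} holds at each vertex.

Finally, $g\in\fA$ acts semilinearly on the deformed category. By projectivity, its action on $P$ lifts to an isomorphism between $P_\bO$ and its twist. Comparing characters, this lift carries the generic summand $(I,i)$ to the summand $(gI,gi)$. This gives the action on the generators.
\end{proof}

\subsection{Intersection numbers}\label{ssec:numbers}

The algebra $\cH$ satisfies Poincar\'e duality, with top degree $m-1$. We regard a homogeneous polynomial in its generators as a function of $\epsilon\in\{0,1\}^m$, by setting $\eta=1$ and $h_j=\epsilon_j$. For $f$ of degree $m-1$ define
\[
\int f=\sum_{r=1}^q(-1)^{r-1}\sum_{|\epsilon|=q+r}f(\epsilon).
\]
This visibly kills multiples of the first and third families of relations. A multiple of a relation in the second family is supported on $|\epsilon|>q$. It is killed too, because a polynomial of degree less than $m$ has alternating sum zero over the whole cube.

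If $g$ depends only on $r=|\epsilon|-q$, then Lucas' theorem, applied to $\binom{2q}{q+r}$, $\binom{2q-1}{q+r-1}$ and $\binom{2q-2}{q+r-2}$, gives
\begin{equation}\label{eq:integrals}
\int g=g(q),\qquad\int\epsilon_1g=\sum_{r=1}^qg(r),\qquad\int\epsilon_1\epsilon_2g=\sum_{r=1}^q(1-r)g(r).
\end{equation}
In particular $\int$ is nonzero, so it is an $\fA$-invariant trace on $\cH$.

By \eqref{eq:chern}, the complete symmetric function $s_j\in C_q$ becomes the coefficient of $v^j$ in $(1-v)^{-r}=(1-v)^{q-r}/(1-v^q)$. Write $\delta_a$ for the indicator function of $r=a$. On the range $1\leq r\leq q$ we find
\begin{equation}\label{eq:complete}
s_{q-3}=\delta_1-2\delta_2+\delta_3,\quad s_{q-2}=\delta_1-\delta_2,\quad s_{q-1}=\delta_1,\quad s_q=1,\quad s_{q+1}=r.
\end{equation}

We now return to $A$. Set $P'=\E^{(q-2)}\E_1^{(q-1)}\cdots\E_{p-1}^{(q-1)}P$, and define exact functors from $\Gamma$-modules to $\fA$-modules by
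\[
\Psi'=\Hom_{H_1T}(P',-),\qquad\Psi=\Psi'\circ\E=\Hom_{H_1T}(\F P',-).
\]
Put $y=x_1+x_2$ and $c=x_1x_2$ in $C_2$. Adjunction, (b) and Lemma \ref{lem:simples} give
\[
\cM:=\Psi'M_2=\cH\otimes_{C_q}C_{2,q},\qquad\cZ:=\Psi'\E^{(2)}L_4=\cM/\ker c^{m-4}.
\]
These are Poincar\'e duality algebras of top degrees $2m-5$ and $3$. The trace on $\cZ$ is $\langle f\rangle=\int\partial(c^{m-4}f)$. Here the Gysin map $\partial:C_{2,q}\to C_q$ sends the Schur polynomial $s_{a+q-2,\,b+q-2}(x_1,x_2)$ to $s_as_b-s_{a+1}s_{b-1}$. From \eqref{eq:complete} we obtain:
\[
\begin{array}{c|ccccc}
f&1&y&c&y^2-c&cy\\\hline
\partial(c^{m-4}f)&\delta_2&2\delta_2-\delta_3&\delta_2&3\delta_2-3\delta_3&2\delta_2
\end{array}
\]
Moreover $y^3=2cy$ in $\cZ$, because $C_2$ acts through $H^\bullet(\Gr(2,4))$.

Identify $\Bbbk^m$ with the span of the $h_j$, so that $w=\sum h_j$ becomes the function $r$. As $q\neq2$, and $3=0$ when $q=3$, the formulae \eqref{eq:integrals} give
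\begin{equation}\label{eq:numbers}
\begin{gathered}
\langle c\eta\rangle=\langle cy\rangle=\langle y^2\eta\rangle=\langle y^3\rangle=0,\qquad\langle ch_j\rangle=\langle y^2h_j\rangle=\langle ywh_j\rangle=1,\\
\langle\eta yh_j\rangle=1,\qquad\langle\eta wh_j\rangle=2.
\end{gathered}
\end{equation}
Since $\cZ^1$ is spanned by $\eta$, $y$ and the $h_j$, it follows that $y^2=c$ in $\cZ$.

\begin{rem}
For $q=3$ the same sums over $\mathbb Z$ give $\langle ch_j\rangle=1$, $\langle c\eta\rangle=0$ and $\langle cy\rangle=3$. Thus the curve class $c$ has degree one on some divisor, but degree divisible by $p$ on every invariant divisor. This is the source of the extension $\Delta$.
\end{rem}

\begin{lem}\label{lem:numerics}
We have $\Psi\bar A=\cZ/y\cZ$ and $\dim\Psi L_3=2$. Moreover:
\begin{enumerate}
\item the module $\Delta$ embeds in $\Psi\bar A_3$, which also contains everything of degree at least two;
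\item the module $\Psi(\bar A_3/\bar A_2)$ is concentrated in degree one, and the image of $\Delta$ in it is $D$;
\item the module $\Psi\bar A_2$ has only trivial composition factors.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be the outer dot on $\E A=\E^2L_4$. Since $C_4^+$ acts by zero, $x+z=-y$ and $xz=y^2-c$. So \eqref{eq:divided} gives
\[
\Psi A=\cZ[x]/(x^2+yx),\qquad x^j(f+f'x)=(-y)^{j-1}(f-yf')x.
\]
Hence $\Psi\bar A=\cZ/y\cZ$, and $\Psi\bar A_j$ is the image of $\ker y^{j-1}$. Also $\Psi L_3\cong y^2\cZ$, which has dimension two by \eqref{eq:numbers}.

Consider the form $(f,f')\mapsto\langle yff'\rangle$ on $\cZ^1$. By symmetry its values on the $h_j$ are $a\delta_{ij}+b$ for scalars $a$ and $b$, and $a=\langle ywh_j\rangle=1$. Its restriction to $\Delta$ therefore has radical $\Bbbk w$. By \eqref{eq:numbers}, $y$ is orthogonal to $\Delta$, so $\Delta\subset\ker y^2$. It also follows that an element of $\Delta$ lying in $\ker y+\Bbbk y$ is a multiple of $w$.

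Conversely $w-y\in\ker y$. Indeed it is orthogonal to the $h_j$ by \eqref{eq:numbers}, and to $\eta$ and $y$ by \eqref{eq:numbers} together with $p\mid m$. However $w\notin\Bbbk y$, as one sees by pairing with $yh_j$ and $\eta h_j$. This proves (1) and the second half of (2). The first half of (2) holds because $y^2\neq0$ and $\cZ^2\subset\ker y+\Bbbk yh_1$.

Modulo trivial composition factors, each of $\cZ^1$ and its dual $\cZ^2$ has class $[D]$. One copy is accounted for by $y\cZ^1$, and the other by $\Psi(\bar A_3/\bar A_2)$. This gives (3).
\end{proof}

\subsection{Construction of the subquotient}\label{ssec:subquotient}

It remains to show that $\Delta\subset\Psi\bar A_3$ comes from a subquotient of $A$ which is semisimple over $H_1T$. For this we must control the actions of $B'=\End_{H_1T}(P')$ and $B=\End_{H_1T}(\F P')$. We begin with $B'$.

\begin{lem}\label{lem:support}
There are a character $\chi$ of $B'$ and a subspace $\cX\subset\cM^{\geq2}$, stable under $B'$ and $\fA$, such that $h_j\cdot b\in\chi(b)h_j+\cX$ for all $j$ and all $b\in B'$.
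\end{lem}

\begin{proof}
By Proposition \ref{prop:toric} and \eqref{eq:divided}, $\Hom(P'_\bO,M_{2,\bO})$ is the completion of a graded ring of functions on triples $(I,i,J)$. Here $J\subset I\cup\{i\}$ has two elements, and $x_1,x_2$ take the values $t_l$ with $l\in J$. The algebra $\End(P'_\bO)$ surjects onto $B'$. Its action commutes with $y$ and $c$, which determine $J$. So it preserves the functions that vanish whenever $j\in J$. Their image $\cX_j\subset\cM$ is a graded $B'$-submodule, and $\fA$ permutes the $\cX_j$.

No nonzero constant vanishes in this way. Suppose that $f=\sum_l(a_lh_l+a_l't_l)+a\eta+a'y$ does. As $q\geq3$, we may vary $J\ni j$ while fixing $(I,i)$, which gives $a'=0$. For $l\neq j$, the coefficient of $t_l$ is $a_l'$ when $l\notin I\cup\{i\}$, and $a_l+a_l'$ when $l\in I$. So $a_l=a_l'=0$. Taking $j\in I$ then shows that $f$ is a multiple of $h_j-t_j$, which does vanish as required. Hence $\cX_j=\Bbbk h_j\oplus\cX_j^{\geq2}$.

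The $B'$-linear map $c^{m-3}$ kills $\cM^{\geq2}$. By \eqref{eq:numbers}, it sends every $h_j$ to the same generator of the top degree of $\cM$. So each $\cX_j^{\geq2}$ is a submodule, and $B'$ acts on all the lines $\cX_j/\cX_j^{\geq2}$ by one character. We take $\cX=\sum_j\cX_j^{\geq2}$.
\end{proof}

To pass from $B'$ to $B$ we need a quotient of $\bar A_3$ which is killed by $\E^2$.

\begin{lem}\label{lem:quotient}
There is an $H$-submodule $N\subset\bar A$ such that $\Psi N$ lies in degrees at least two and $\E^2\big((\bar A_3+N)/N\big)=0$.
\end{lem}

\begin{proof}
Write $\xi$ for the dot on $M_1$, and let $N_1\subset M_1$ be the kernel of $\xi^{m-3}$. Let $\tau:\F^{(2)}M_1\to M_3$ be adjoint to the map $M_1\to\E^{(2)}M_3$ given by $f\mapsto f\otimes1$. Define $N$ as the image of $\tau(\F^{(2)}N_1)$ in $\bar A$. By Lemma \ref{lem:simples},
\[
\E^{(2)}(\ker\pi_3)=N_1\otimes1+C_3^+\,\E^{(2)}M_3\ \subset\ \E^{(2)}\big(\tau(\F^{(2)}N_1)+C_3^+M_3\big).
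\]
This gives the second assertion. For the first, we must bound the kernel of $\xi^{m-3}$ on $\Psi\F^{(2)}M_1$.

We claim that $\xi^{m-3}$ is injective on $\cH\otimes_{C_q}C_{1,q}$ in degrees at most two. Write $h_J=\prod_{j\in J}h_j$. In the deformed ring, $\prod_{j\notin J}(\xi-t_j)\prod_{j\in J}(h_j-t_j)$ vanishes at every vertex, because $\xi=t_l$ with $l\in I\cup\{i\}$, and then $h_l=t_l$. So $\xi^{m-|J|}h_J=0$. The Gysin map sends $\xi^{q-1+j}$ to $s_j$. For $|J|\leq2$, equations \eqref{eq:integrals} and \eqref{eq:complete} therefore show that $\xi^{m-1-|J|}h_J\eta^{q-1}$ has trace $\int s_{q-|J|}h_J\eta^{q-1}=1$.

A given degree at most two is spanned by monomials $h_J\xi^b\eta^e$, indexed by pairs $(J,b)$. Pair these with the classes $h_{J'}\xi^{m-1-|J'|-b'}\eta^{e'}$ of complementary degree, indexed by the same pairs. These classes are multiples of $\xi^{m-3}$, and $e'\geq0$ because $q\geq3$. The pairing vanishes when $|J\setminus J'|+b>b'$, and equals one when $(J,b)=(J',b')$. Its matrix is unitriangular, which proves the claim.

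By (b), $\Psi\F^{(2)}M_1=\cM\otimes_{C_2}C_{2,3}\otimes_{C_3}C_{1,3}$. The ring $C_{2,3}\otimes_{C_3}C_{1,3}$ is the cohomology of the blow-up of $\Gr(2,m)\times\mathbb P^{m-1}$ along the incidence variety. As a graded $C_2\otimes C_1$-module, it is therefore the sum of $C_2\otimes C_1$ and of copies of $C_{1,2}$ shifted up by at least one. On $\cM\otimes C_1$, the kernel of $\xi^{m-3}$ consists of the multiples of $\xi^3$. On $\cM\otimes_{C_2}C_{1,2}$, which is free over $\cH\otimes_{C_q}C_{1,q}$, the claim puts the kernel in degrees at least three. Hence $\Psi\F^{(2)}N_1$ is spanned by multiples of $\xi^3$ and elements of degree at least four.

In the $C_3$-basis $1,\xi,\xi^2$ of $C_{1,3}$, the map $\tau$ is given by three elements of $\End_H(M_3)=C_3$. So it lowers degrees by at most two. Since $\xi^3\in C_3^+C_{1,3}$, it sends multiples of $\xi^3$ into $C_3^+\Psi M_3$, which maps to zero in $\Psi\bar A$. Thus $\Psi N$ lies in degrees at least two.
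\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Put $\widetilde A=(\bar A_3+N)/N$. By (c), the algebra $B=\Hom_{H_1T}(P',\E\F P')$ is spanned by elements of $B'$ composed with powers of the dot, together with maps factoring through $\F\E P'$. The latter act by zero on $\Psi\widetilde A$, because
\[
\Hom_{H_1T}(\F\E P',\E\widetilde A)=\Hom_{H_1T}(\E P',\E^2\widetilde A)=0.
\]
The dot acts as $z=-x-y$, which is zero on $\cZ/y\cZ$. So $B$ and $B'$ have the same image in $\End(\Psi\widetilde A)$.

Let $\cY'\subset\cY$ be the images of $\cX\subset\Delta+\cX$ under the $B'$-linear map $\cM\to\Psi(\bar A/N)$. By Lemmas \ref{lem:numerics}(1), \ref{lem:support} and \ref{lem:quotient}, these are $\fA$-stable $B$-submodules of $\Psi\widetilde A$, the quotient $\cY/\cY'$ is $\Delta$, and $B$ acts on it by scalars.

Let $\widetilde R\subset\widetilde A$ be the sum of the images of the maps in $\cY$. Then $\Psi\widetilde R=\cY$, as $\F P'$ is projective. Let $\widetilde R'$ be the largest submodule of $\widetilde R$ with $\Psi\widetilde R'\subset\cY'$. Both are $\Gamma$-submodules, and $\Psi(\widetilde R/\widetilde R')=\Delta$. No nonzero submodule of $\widetilde R/\widetilde R'$ is killed by $\Psi$, and every line in $\Delta$ is $B$-stable. So each line generates a simple $H_1T$-submodule. These submodules span the quotient, and all are isomorphic to one module $S$ with $\dim\Psi S=1$.

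The isomorphism class of $S$ is $\fA$-stable. As at the start of the proof of Theorem \ref{thm:main}, $S$ is then the restriction of a simple $H$-module, and so is a $\Gamma$-module. Since $\fA$ is perfect, $\Psi S$ is trivial. Hence $\widetilde R/\widetilde R'\cong S\otimes\Delta$.

Let $R\subset A_3$ be the preimage of $\widetilde R$, and $\varphi:R\to S\otimes\Delta$ the resulting surjection. On $\Psi\bar R$, the map $\Psi\varphi$ takes the component of degree one. By Lemma \ref{lem:numerics}(2), $\Psi\bar R_2$ consists of the elements for which this component lies in $\Bbbk w$. Hence $\varphi(R_2)=S\otimes\Bbbk w$, and the kernel of $\bar R/\bar R_2\to S\otimes D$ is killed by $\Psi$. The kernel of $R/R_2\to\bar R/\bar R_2$ is
\[
xA/(xA\cap A_2)\cong x^3A\cong L_3.
\]
This is simple, and it differs from $S$ because $\dim\Psi L_3=2$. This proves (1).

A simple $\Gamma$-module containing $S$ has the form $S\otimes U$ for a simple $\fA$-module $U$, and $\Psi(S\otimes U)=U$. So (2) follows from Lemma \ref{lem:numerics}(3).
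\end{proof}

\end{document}
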